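# The stable image of the Burau representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Birman asked in 1974 which matrices over $\mathbb Z[t^{\pm1}]$ are Burau matrices of braids. We answer this question up to the addition of trivial strands: $M\oplus I_r$ is a Burau matrix for some $r$ if and only if $M$ has column sums $1$ and preserves an explicit triangular form. This proves the stable form of a conjecture of Salter. We also prove that the Burau representation specialized at any algebraic unit of infinite order is arithmetic once the number of strands is large.

## 1. Introduction

Let $R=\mathbb Z[t^{\pm1}]$, with involution $\bar t=t^{-1}$, and put $s=1-t$. Write $M^*$ for the conjugate transpose of $M$, and $M(1)$ for its value at $t=1$. The unreduced Burau representation of the braid group $B_n$ is
$$\rho(\sigma_i)=I_{i-1}\oplus\begin{pmatrix}s&1\\ t&0\end{pmatrix}\oplus I_{n-i-1}.$$

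There are two classical problems about $\rho$. The first is faithfulness. It holds for $n\le3$ and fails for $n\ge5$ (Moody, Long–Paton, Bigelow [Bg]). A proof for $n=4$ appears in a recent preprint of Bharathram, Birman and Brendle [BBB].

The second is Birman's problem of describing the image [Bi, Problem 14]. Calvez and Ito [CI], who relate Burau matrices to Garside normal forms, call it widely open. It is the subject of this paper.

Let $\mathbf 1=(1,\dots,1)$. Let $\Omega_n$ be the $n\times n$ matrix with entries $1$ on the diagonal, $\bar s=1-t^{-1}$ above it, and $0$ below it. Define
$$\Gamma_n=\{M\in GL_n(R):\ \mathbf 1M=\mathbf 1,\ \ M^*\Omega_nM=\Omega_n\}.$$
A check on generators gives $\rho(B_n)\subset\Gamma_n$, which is a form of Squier's unitarity theorem [Sq]. Since $\Omega_n(1)=I$, every $M\in\Gamma_n$ is a permutation matrix at $t=1$. Also, $M\oplus I_r\in\Gamma_{n+r}$ if and only if $M\in\Gamma_n$. For $n\ge3$, $\Gamma_n$ is the group introduced by Salter [Sa], whose Hermitian form is $(1+t)\Omega_n-t\mathbf 1^T\mathbf 1$.

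The best previous results on the image are the following.

* Salter [Sa] proved that $\rho(B_n)$ is $s$-adically dense in $\Gamma_n$ for $n\geq5$. He conjectured that $\rho(B_n)=\Gamma_n$ for these $n$ (Conjecture 1.1 of the arXiv version).
* Lee proved that $\rho(B_3)$ has infinite index in $\Gamma_3$ [L1], and that $\rho(B_4)\ne\Gamma_4$ if $\rho$ is faithful on $B_4$ [L2].
* Venkataramana [V1] proved that the image at a primitive $d$-th root of unity, $d\ge3$, is arithmetic when $n>2d$.

These concern a completion, a small number of strands, or a specialization. Our main theorem realizes matrices exactly over $R$.

**Theorem A.** *Let $M$ be an $n\times n$ matrix over $R$. There exist $r\ge0$ and $\beta\in B_{n+r}$ with $\rho(\beta)=M\oplus I_r$ if and only if $M\in\Gamma_n$. Equivalently, $\rho(B_\infty)=\bigcup_n\Gamma_n$.*

Thus the two identities defining $\Gamma_n$ are the only obstructions that survive the addition of trivial strands. By Lee's theorem, one cannot always take $r=0$. We give no bound on $r$, and Salter's conjecture for a fixed $n\ge5$ remains open.

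The first step is a classification of orbits. Let $R^\infty=\bigcup R^n$, and let $\Omega$ be the infinite matrix with upper left blocks $\Omega_n$. For a column $u\in R^\infty$, let $\Sigma u$ be the sum of its coordinates and put $q(u)=u^*\Omega u$. Call $u$ *unimodular* if its coordinates generate the unit ideal.

**Theorem B.** *Let $u,v\in R^\infty$ be unimodular, and suppose that some coordinate of $u(1)$ equals $1$. Then $u$ and $v$ lie in the same $B_\infty$-orbit if and only if $\Sigma u=\Sigma v$, $q(u)=q(v)$, and $v(1)$ is a permutation of $u(1)$.*

For example, the columns of the matrices in $\rho(B_\infty)$ are exactly the vectors with $\Sigma u=q(u)=1$. Theorem B also extends arithmeticity from roots of unity to all algebraic units.

**Theorem C.** *Let $\tau$ be an algebraic unit that is not a root of unity, and let $K=\mathbb Q(\tau+\tau^{-1})$. For all sufficiently large $n$, the determinant-one elements in the image of the reduced Burau representation of $B_n$ at $t=\tau$ form an arithmetic subgroup of $\mathbf G_n(K)$. Here $\mathbf G_n=SL_{n-1}$ if $\tau\in K$. Otherwise $\mathbf G_n$ is the special unitary group of Squier's form relative to $\mathbb Q(\tau)/K$.*

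**Method.** The form $\Omega$ has no nonzero isotropic vectors, because $\Omega(1)$ is positive definite. The usual arguments with hyperbolic planes and unipotent elements are therefore unavailable over $R$, even stably.

We work instead in the monoid of braid orbits. Vectors with the same invariants become equivalent after adjoining a suitable auxiliary vector, as in the Conway–Parker argument [FV]. The main new point is that any auxiliary vector divisible by $s$ can be produced from a unimodular vector using only trivial strands (Lemma 1). This gives Theorem B, which shows that every algebraic half twist is a Burau matrix. Sections 4–6 show that these half twists generate $\bigcup\Gamma_n$.

Theorem A uses two outside results, both stated where needed: the Bass–Heller–Swan theorem, and the realization of Blanchfield forms by Seifert matrices.

**Notation.** Put $E=\rho(B_\infty)$ and $\Gamma=\bigcup\Gamma_n$. A vector $u$ is *balanced* if $\Sigma u=0$. The balanced vectors in $R^n$ form the reduced Burau module $V_n$. Since $\Omega^*-t\Omega=s\mathbf 1^T\mathbf 1$,
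$$\overline{v^*\Omega u}=t\,u^*\Omega v\qquad\text{if $u$ or $v$ is balanced.}\tag{1}$$
If $u\in V_n$, then $u^*\Omega e_j=0$ for $j>n$.

## 2. The monoid of orbits

Let $\mathcal W$ be the monoid with generators $\langle a\rangle$ for $a\in R$, called *letters*, and relations
$$\langle0\rangle=1,\qquad \langle a\rangle\langle b\rangle=\langle b+sa\rangle\langle ta\rangle .$$
We read a vector as the word formed by its coordinates. The second relation is the action of a braid generator, and that generator sends $(0,b)$ to $(b,0)$. Hence two vectors lie in the same $E$-orbit exactly when they are equal in $\mathcal W$.

For $\lambda\in R$, let $\lambda u$ be obtained by multiplying every letter of $u$ by $\lambda$. This is an endomorphism of $\mathcal W$. The ideal $\mathfrak a(u)$ generated by the letters is an invariant of $u\in\mathcal W$. So is its *type*, which consists of $\Sigma u$, $q(u)$, and the multiset of nonzero coordinates of $u(1)$. We have
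$$q(uv)=q(u)+q(v)+\bar s\,\overline{\Sigma u}\,\Sigma v .$$
In particular, the types of $uv$ and $u$ determine that of $v$.

The defining relations give
$$\langle a\rangle\langle b\rangle=\langle b+sa\rangle\langle ta\rangle=\langle\bar tb\rangle\langle a+\bar sb\rangle,\tag{2}$$
$$\langle a\rangle=\langle\bar ta\rangle\langle\bar sa\rangle=\langle sa\rangle\langle a\rangle\langle-sa\rangle,\tag{3}$$
$$\langle a\rangle\langle b\rangle=\langle\bar tc\rangle\langle\bar tb+\bar sc\rangle,\quad\text{where }c=a+\bar sb,\tag{4}$$
$$u\langle b\rangle=\langle b+s\Sigma u\rangle\,(tu).\tag{5}$$
For the last equality in (3), write $\langle a\rangle=\langle sa\rangle\langle ta\rangle$ and apply the first equality to $\langle ta\rangle$.

If $u$ is balanced, (5) with $b=0$ gives $u=tu$. Then (5) shows that $u$ is central. So **balanced words are central and invariant under multiplication by $t$**.

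Put $D(a)=\langle a\rangle\langle-a\rangle$. By (2), $D(a)=D(-ta)$. Hence $D(\pm t^ia)=D(a)$ for all $i$.

Finally, $\rho(\sigma_1^2)\equiv I-s(e_1-e_2)(e_1-e_2)^T \pmod{s^2}$. Taking products of powers of conjugates, we find for any integers $k_j$ a braid whose effect on $u$, modulo $s^2\mathfrak a(u)$, is
$$u_1\mapsto u_1+s\sum_{j\geq2}k_j(u_j-u_1),\qquad u_j\mapsto u_j+sk_j(u_1-u_j)\quad(j\ge2).\tag{6}$$

**Lemma 1 (extraction).** *Let $\mathfrak a=\mathfrak a(u)$, and let $w$ be any word with letters in $s\mathfrak a$. Then $u=wu'=u''w$ for some words with $\mathfrak a(u')=\mathfrak a(u'')=\mathfrak a$.*

*Proof.* By (2), reversing words and conjugating their letters is an anti-automorphism of $\mathcal W$. So it suffices to treat left factors. By induction on length, we may assume $w=\langle d\rangle$.

*Step 1: the ideal of the remaining factor.* We claim that $u=xy$ with $\mathfrak a(x)=\mathfrak a$ and $\mathfrak a(y)=s\mathfrak a$. By induction, write $u=\langle a\rangle x'y'$, where $x'y'$ is such a factorization of the tail. Replace $\langle a\rangle$ by $\langle\bar ta\rangle\langle\bar sa\rangle$, and move $\langle\bar sa\rangle$ across $x'$ by the first equality in (2). This multiplies that letter by a power of $t$ and changes the letters of $x'$ by multiples of $a$. The claim follows.

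If $x=\langle d'\rangle x''$ with $d'\in s\mathfrak a$, then $\mathfrak a(x''y)=\mathfrak a$. Thus, by applying the constructions below to $x$ instead of $u$, we can always arrange that the remaining factor has ideal $\mathfrak a$.

*Step 2: the case $d\in s^3\mathfrak a$.* Write $d=s(a_1+\dots+a_l)$, where each $a_j$ has the form $\pm t^is^2c$ for a letter $c$ of $u$. By (3),
$$\langle c\rangle=\langle sc\rangle^2\langle c\rangle\langle-sc\rangle^2 .$$
Expanding both letters of $\langle sc\rangle^2$ by (3) produces the subword $\langle-s^2c\rangle\langle s^2c\rangle=D(s^2c)$. The letter $c$ survives, so we may repeat this as often as we like. By centrality, $u$ has the left factor
$$D(a_1)\cdots D(a_l)=\langle a_1\rangle\cdots\langle a_l\rangle\langle-a_l\rangle\cdots\langle-a_1\rangle .$$
By (5) with $b=0$, the word $\langle a_1\rangle\cdots\langle a_l\rangle$ has the left factor $\langle d\rangle$.

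*Step 3: approximation.* We show by induction on $k\geq2$ that, for every $u$ and every $d\in s\mathfrak a$, some letter congruent to $d$ modulo $s^k\mathfrak a$ is a left factor of $u$.

For $k=2$, apply (6) to $\langle0\rangle u$, noting that the letters of $u$ generate $\mathfrak a/s\mathfrak a$ as an abelian group.

For the inductive step, write $u=\langle d'\rangle u'$ with $d'\equiv td \pmod{s^2\mathfrak a}$ and $\mathfrak a(u')=\mathfrak a$. Define $\delta\in s\mathfrak a$ by $d'+\bar s\delta=td$. Split off from $u'$ a letter congruent to $\delta$ modulo $s^k\mathfrak a$, and apply (4). The first letter becomes congruent to $d$ modulo $s^{k+1}\mathfrak a$.

*Step 4: exact extraction.* Repeat the last construction with $d'\equiv td\pmod{s^4\mathfrak a}$. Now $\delta\in s^3\mathfrak a$, so Step 2 splits off $\langle\delta\rangle$ exactly. Then (4) makes the first letter equal to $d$. ∎

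The next lemma is a variant of Clauwens's computation of the adjoint group of an Alexander quandle [Cl].

**Lemma 2.** *If $u$ and $v$ have the same type, then $zu=zv$ for some word $z$.*

*Proof.* Let $\mathcal G$ be the localization of $\mathcal W$ at the central submonoid of balanced words. It is a group, because every $D(a)$ is inverted. We must show that $u=v$ in $\mathcal G$.

In the abelianization, written additively, we have $\langle a\rangle+\langle b\rangle=\langle b+sa\rangle+\langle ta\rangle$. Subtracting the case $b=0$ gives $\langle b+sa\rangle=\langle b\rangle+\langle sa\rangle$. The class of $u$ is therefore
$$\sum_i\langle u_i(1)\rangle+\langle\Sigma u-(\Sigma u)(1)\rangle,$$
which depends only on its type. Hence $u^{-1}v\in[\mathcal G,\mathcal G]$.

The kernel of $\Sigma:\mathcal G\to R$ is central and fixed by multiplication by $t$. So the commutator of two elements depends only on their sums $a,b$. Denote it by $[a,b]$. It is biadditive and alternating, and $[ta,tb]=[a,b]$. Thus $[\mathcal G,\mathcal G]$ is generated by the central elements $[1,t^k]$ with $k\ge1$.

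The formula for $q(uv)$ makes $(\Sigma,q)$ a homomorphism from $\mathcal W$ to a group, so it extends to $\mathcal G$. On $\ker\Sigma$ the function $q$ is additive, and $q([1,t^k])=\bar s(t^k-t^{-k})$. These values are linearly independent over $\mathbb Z$, so $q$ is injective on $[\mathcal G,\mathcal G]$. Since $q(u^{-1}v)=0$, we get $u=v$ in $\mathcal G$. ∎

### Proof of Theorem B

The conditions say that $u$ and $v$ have the same type, which is clearly necessary. For sufficiency we induct on the number $k$ of letters outside $sR$.

*The case $k=1$.* Move that letter to the front of both words. Call the first letters $a$ and $a'$; both are congruent to $1$ modulo $s$. By (6), we may assume that all other letters lie in $s^2R$.

Comparing sums gives $a'=a+s^2c$ for some $c\in R$. Comparing $q$ gives $a\bar a\equiv a'\bar a'\pmod{s^3}$, so $2c(1)=0$. Hence $a\equiv a'\pmod{s^3}$.

By (3), we can write $u=\langle\bar ta\rangle(sw)$ and $v=\langle\bar ta'\rangle(sw')$. Here $w$ and $w'$ are unimodular, and each has exactly one nonzero coordinate at $t=1$, namely $-1$.

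Define $\delta\in sR$ by $\bar ta+\bar ss\delta=\bar ta'$. By Lemma 1, $w=\langle\delta\rangle w_1$ with $w_1$ unimodular. Apply (4) to $\langle\bar ta\rangle\langle s\delta\rangle$ in $u$, and to $\langle\bar ta'\rangle\langle0\rangle$ in $v$. With $b=\bar t^2a'$, this gives
$$u=\langle b\rangle(sx),\qquad v=\langle b\rangle(sx').$$
The words $x,x'$ are unimodular, and at $t=1$ both have nonzero coordinates $-1,-1$.

By Lemma 1, $x=\langle s\rangle y$ and $x'=\langle s\rangle y'$. Thus $u=p\,(sy)$ and $v=p\,(sy')$, where $p=\langle b\rangle\langle s^2\rangle$ is unimodular. Since $\Sigma(sy)=s\Sigma y$ and $q(sy)=s\bar s\,q(y)$, the words $y$ and $y'$ have the same type.

Lemma 2 gives $z$ with $zy=zy'$, and Lemma 1 gives $p=p'(sz)$. Therefore
$$u=p'(sz)(sy)=p'(sz)(sy')=v .$$

*The case $k\ge2$.* Arrange that the first letters satisfy $a(1)=a'(1)\neq0$, and that each word has a later letter congruent to $1$ modulo $s$.

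In (6), use the exponent $j$ for that later letter and $-j$ for an appended zero. This changes $a$ by $js$ modulo $s^2$. So we may assume $a\equiv a'\pmod{s^2}$.

By (3), $u=\langle\bar ta\rangle w$ and $v=\langle\bar ta'\rangle w'$. The ideals of $w$ and $w'$ contain $sR$ and an element congruent to $1$ modulo $s$. So both words are unimodular.

Define $\delta\in sR$ by $\bar ta+\bar s\delta=\bar ta'$. Split off $\langle\delta\rangle$ from $w$ and $\langle0\rangle$ from $w'$, and apply (4). We obtain $u=\langle b\rangle x$ and $v=\langle b\rangle x'$, where $x,x'$ are unimodular and of the same type. By induction, $x=x'$. ∎

## 3. Roots

If $u$ is balanced, then $\overline{q(u)}=tq(u)$ by (1). So $q(u)$ vanishes at $t=-1$, and
$$N(u)=q(u)/(1+\bar t)$$
is a symmetric Laurent polynomial. The function $N$ is additive on products of balanced words, and $N(D(a))=a\bar a$.

A *root* is a balanced vector $v$ with $N(v)=1$. For example, every $e_i-e_j$ with $i\neq j$ is a root. The *reflection* in a root $v$ is
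$$r_v=I-vv^*\Omega,\qquad\text{with inverse } r_v^{-1}=I-t\,vv^*\Omega .$$
A direct computation gives $r_{e_i-e_{i+1}}=\rho(\sigma_i)^{-1}$.

**Proposition 3.** *For every root $v$, the reflection $r_v$ lies in $E$.*

*Proof.* The integer vector $v(1)$ has sum $0$ and squared length $2$, so it equals some $e_i-e_j$.

Suppose that all coordinates of $v$ lie in a maximal ideal $\mathfrak m$. Then $1+t\in\bar{\mathfrak m}\mathfrak m$. Hence $\mathfrak m=(p,1+t)=\bar{\mathfrak m}$ for a prime $p$, and $1+t\in\mathfrak m^2$. This is false modulo $p$. So $v$ is unimodular.

By Theorem B, $v=g(e_1-e_2)$ for some $g\in E$. Then $r_v=g\rho(\sigma_1)^{-1}g^{-1}$. ∎

**Lemma 4.** *If $f=\bar f\in R$ and $f(1)>0$, there is a unimodular balanced vector $z$ with $N(z)=f$.*

*Proof.* The elements $\lambda\bar\lambda$ generate the additive group of symmetric polynomials. So we can write
$$f=f(1)+s\bar s\Big(\sum_i\mu_i\bar\mu_i-\sum_j\lambda_j\bar\lambda_j\Big).$$
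By Lemma 1, $D(1)=\big(\prod_jD(s\lambda_j)\big)z_0$ with $z_0$ unimodular. Take $z=z_0D(1)^{f(1)-1}\prod_iD(s\mu_i)$. ∎

Call a matrix with finitely many columns in $R^\infty$ *split* if it has a left inverse. Equivalently, its columns are independent modulo every maximal ideal. We use the same term over $\mathbb Z$.

**Lemma 5.** *Let $F$ be a split matrix with $k$ balanced columns, let $c\in R^k$, and let $v_0=e_a-e_b$. Suppose that $F(1)^Tv_0=c(1)$ and that $[F(1)\,|\,v_0]$ is split over $\mathbb Z$. Then there is a root $v$ such that $v(1)=v_0$, $F^*\Omega v=c$, and $[F\,|\,v]$ is split.*

*Proof.* Choose $n$ so that $R^n$ contains $v_0$ and the columns of $F$. The map $\phi=F^*\Omega:R^n\to R^k$ is onto. So there is $u\in v_0+sR^n$ with $\phi(u)=c$.

The module $\ker\phi$ maps onto $\ker\phi(1)$, and $v_0$ is not in the rational span of the columns of $F(1)$. So there is $w\in\ker\phi$ with $w(1)\cdot v_0<0$.

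Make $u$ and $w$ balanced by appending an $(n+1)$-st coordinate. This preserves the properties above. For $j\in\mathbb Z$ put $u_j=u+js\bar s\,w$. Then
$$1-N(u_j)=s\bar s f_j,\qquad f_j=\bar f_j,\qquad f_j(1)=f_0(1)-j\,w(1)\cdot v_0 .$$
Choose $j$ with $f_j(1)>0$. Take $z$ as in Lemma 4 with $N(z)=f_j$, supported beyond coordinate $n+1$. Then $v=u_j+sz$ is a root with $v(1)=v_0$ and $F^*\Omega v=c$.

Modulo a maximal ideal containing $s$, the columns of $[F\,|\,v]$ are independent by hypothesis. Modulo any other maximal ideal they are independent because $sz$ is nonzero there. ∎

## 4. Pairs

We use a version of Wall's parametrization of isometries [W]. A *pair* $(F,X)$ of rank $k$ consists of a matrix $F$ with $k$ balanced columns in $R^\infty$ and a matrix $X\in GL_k(\mathbb Q(t))$, such that $X^{-1}$ has entries in $R$ and
$$F^*\Omega F=X+\bar tX^*.\tag{7}$$
Put $g(F,X)=I-FX^{-1}F^*\Omega$.

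For any matrix $M=I-FTF^*\Omega$, the identity $\Omega^*F=t\Omega F$ gives
$$M^*\Omega M-\Omega=\Omega F\,\big(tT^*(F^*\Omega F)T-T-tT^*\big)\,F^*\Omega.\tag{8}$$
Hence $g(F,X)\in\Gamma$. We also have
$$g(FP,P^*XP)=g(F,X)\qquad\text{for }P\in GL_k(R),\tag{9}$$
$$g(F_1,X_1)\,g(F_2,X_2)=g\left([F_1\,|\,F_2],\begin{pmatrix}X_1&F_1^*\Omega F_2\\0&X_2\end{pmatrix}\right).\tag{10}$$
By (7), every pair with $X$ block upper triangular has the form in (10).

In a rank-one pair $(v,1)$ or $(v,\bar t)$, the vector $v$ is a root, and $g$ is $r_v$ or $r_v^{-1}$ respectively. So $g(F,X)\in E$ whenever $X$ is upper unitriangular.

Write $X^{-*}$ for $(X^*)^{-1}$.

**Lemma 6 (exchange).** *Let $(F,X)$ and $(F',Y)$ be pairs with $[F\,|\,F']$ split. Suppose that $F^*\Omega F'=x+\bar ty$ for matrices $x,y$ over $R$, and that $Y$ and $Y'=Y-y^*X^{-1}x$ are invertible over $R$. Then*
$$g(F,X)\;g(F'-FX^{-*}y,\;Y')=g(F',Y)\;g(F-F'Y^{-*}x^*,\;X-xY^{-1}y^*).$$
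*All four terms come from pairs whose first entry is split.*

*Proof.* The matrix $\begin{pmatrix}X&x\\y^*&Y\end{pmatrix}$ satisfies (7) for $[F\,|\,F']$. Its inverse has entries in $R$, by block inversion.

The base change $\begin{pmatrix}I&-X^{-*}y\\0&I\end{pmatrix}$ makes it block upper triangular with diagonal blocks $X,Y'$. Then (9) and (10) give the left side. Interchanging the two blocks and repeating the argument gives the right side. Base changes preserve splitness. ∎

A pair is *regular* if $F$ is split and $X^{-1}(1)\in GL_k(\mathbb Z)$. A regular pair is *normal* if:

* the columns of $F(1)$ are $e_{b_i}-e_{a_i}$, where the $b_i$ are distinct and differ from all the $a_j$;
* $X(1)$ is upper unitriangular.

For a normal pair, the edges $\{a_i,b_i\}$ form a disjoint union of stars, and $F(1)^Te_{b_i}=e_i$. We will use the fact that the edge vectors $e_a-e_b$ of a forest form a split integer matrix.

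**Lemma 7.**

*(a) Every regular pair becomes normal after a base change in $GL_k(\mathbb Z)$.*

*(b) Let $(F,X)$ be normal of rank $k$, and let $x$ be a $k\times k$ matrix over $sR$. There is a pair $(F',I_k)$ such that $[F\,|\,F']$ is split and $F^*\Omega F'=x+\bar tI$. The columns of $F'(1)$ are $e_{b_i}-e_{c_i}$, with distinct new indices $c_i$.*

*Proof.* (a) Let $\pi$ be the permutation matrix $g(F,X)(1)$. Then
$$I-\pi=F(1)X(1)^{-1}F(1)^T .$$
So the columns of $F(1)$ are a basis of $(I-\pi)\mathbb Z^\infty$, and $X(1)$ is determined by $\pi$ and $F(1)$.

Write each cycle of $\pi$ as a product $(a\,b)(a\,b')\cdots$ of distinct transpositions with a common point. The vectors $e_b-e_a,\ e_{b'}-e_a,\dots$ form another basis of this lattice. In that basis $X(1)$ is upper unitriangular, by (10) at $t=1$.

(b) Apply Lemma 5 $k$ times, requiring each new root to be orthogonal to the previously chosen ones. At $t=1$ the edges always form a forest. ∎

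To *stabilize* a pair, append to $F$ some roots $e_{j+1}-e_j$ with disjoint supports beyond that of $F$, and replace $X$ by $X\oplus I$. This preserves normality and multiplies $g(F,X)$ by an element of $E$.

## 5. Pairs with invertible $X$

Fix $k$. For $l\ge k$, call $y\in R^l$ *short* if $y(1)$ is $0$, or $\pm e_i$, or $e_i-e_j$ with $\max(i,j)>k$. Call a matrix $I+xy^*$ *basic* if $x\in sR^l$, $y$ is short, and its determinant $1+y^*x$ lies in $\{1,t,\bar t\}$. Inverses of basic matrices are basic.

**Lemma 8.** *If $U\in GL_k(R)$ and $U(1)=I$, then some $U\oplus I$ is a product of basic matrices.*

*Proof.* The determinant of $U$ is a power of $t$, and $\operatorname{diag}(t,1,\dots,1)$ is basic. So assume $\det U=1$.

By the Bass–Heller–Swan theorem [BHS], $SK_1(R)=0$. That is, some $U\oplus I$ is a product of elementary matrices. Split each off-diagonal entry $a$ as $a(1)+s\lambda$. Since $U(1)=I$, this expresses $U\oplus I$ as a product of integer conjugates of elementary matrices with off-diagonal entry in $sR$.

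Each such factor has the form $I+s\lambda\,xy^T$, where $x,y$ are integer vectors and $y^Tx=0$. It is the product of $I+s\lambda(1)xy^T$ and the basic matrix $I+s(\lambda-\lambda(1))xy^T$. It therefore suffices to treat $I+sxy^T$.

Choose an integer $m>\max|x_i|$. Add $2m+1$ new coordinates, and let $x'$ be the vector supported on them with entries $-m,\dots,m$. Put $z=x+x'$. Then
$$I+sxy^T=(I+szy^T)\prod_i(I-sy_i\,x'e_i^T).$$
The factors in the product over $i$ are basic.

Now consider the group of all invertible matrices $I+szw^*$, with $w$ a vector over $R$. The map $w\mapsto w(1)$ is a homomorphism from this group to the integer lattice. Its kernel consists of basic matrices, because a unit of $R$ congruent to $1$ modulo $s^2$ equals $1$.

The following choices of $w$ also give basic matrices:

* $w=e_j$, where $j$ is the new index with $z_j=0$;
* $w=e_i-e_j$, where $j$ is new and $z_j-z_i\in\{0,1\}$.

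These vectors generate the integer lattice. So the group is generated by basic matrices, and it contains $I+szy^T$. ∎

**Proposition 9.** *If $(F,X)$ is a pair with $F$ split and $X\in GL_k(R)$, then $g(F,X)\in E$.*

*Proof.* Make the pair normal, and apply Lemma 8 to $X^{-1}X(1)$. After stabilizing, we have $XU_1\cdots U_m=X(1)$ with each $U_i$ basic.

Since $X(1)$ is upper unitriangular, it suffices to prove the following. If $U=I+xy^*$ is basic, there is a pair $(F'',XU)$, with $F''$ split and $F''(1)=F(1)$, such that $g(F,X)\in E\,g(F'',XU)\,E$.

Choose $\eta\in\{1,\bar t\}$ with $\eta\det U\in\{1,\bar t\}$, and put $x_1=-\eta Xx$. Let $c,c'$ be indices not occurring in $F(1)$. According as $y(1)$ is $0$, $\pm e_i$ or $e_i-e_j$, put
$$v_0=e_c-e_{c'},\qquad \pm(e_{b_i}-e_c),\qquad\text{or}\qquad e_{b_i}-e_{b_j}.$$
Then $F(1)^Tv_0=y(1)$. Adding the edge $v_0$ leaves a forest. In the third case this is because one of the edges $i,j$ was added by stabilization and is a separate component.

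Lemma 5 gives a root $v$ with $[F\,|\,v]$ split and $F^*\Omega v=x_1+\bar ty$. Apply Lemma 6 with $(F',Y)=(v,\eta)$. Here
$$Y'=\eta\det U\in\{1,\bar t\},\qquad X-x_1\eta^{-1}y^*=XU .$$
The two rank-one factors lie in $E$ by Proposition 3. Finally, $F''(1)=F(1)$ because $x_1(1)=0$. ∎

## 6. Proof of Theorem A

Let $(F,X)$ be a regular pair of rank $k$, and put $T=X^{-1}$. Consider the form
$$b_X(u,v)=u^*Xv\in\mathbb Q(t)/R$$
on $R^k$. By (7), $sb_X$ is Hermitian, and the left and right radicals of $b_X$ coincide. These radicals are $T^*R^k$ and $TR^k$. So $b_X$ is a nonsingular form on $H_X=R^k/TR^k$, which we call the *linking form* of $X$. Since $T(1)$ is invertible, $s$ acts invertibly on $H_X$.

We use the following classical result of Kearton, Levine and Trotter. An algebraic proof is in [Ra, Theorem 3.10].

> **Realization theorem.** Let $H$ be the cokernel of a square matrix over $R$ whose value at $t=1$ is invertible over $\mathbb Z$. Every nonsingular Hermitian form $H\times H\to\mathbb Q(t)/R$ is isometric to the form $s\,u^*(tS-S^T)^{-1}v$ on $\operatorname{coker}(tS-S^T)$, for some integer matrix $S$ with $\det(S-S^T)=1$.

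Consequently, $b_X$ is isometric to the form $\bar tA^{-1}$ on $\operatorname{coker}A$, where $A=S-\bar tS^T$.

Now let $M\in\Gamma_n$. We must show that $M\in E$.

**Step 1: write $M$ as a regular pair.** After multiplying by a Burau matrix, assume that $M(1)$ is an $n$-cycle. The matrix
$$(I-M)\Omega_n^{-1}=\Omega_n^{-1}(I-M^{-1})^*$$
has zero row sums and zero column sums. So it equals $FTF^*$, where $F=[e_2-e_1|\cdots|e_n-e_1]$ and $T$ has entries in $R$.

The image of $I-M(1)$ is the whole lattice of balanced vectors in $\mathbb Z^n$. Hence $T(1)$ is invertible over $\mathbb Z$. By (8), $X=T^{-1}$ satisfies (7). Thus $M=g(F,X)$ for a regular pair.

Choose $S$ for $b_X$, of size $m$. The integer $m$ is even. Two operations leave the linking form unchanged:

* adding a block $\begin{pmatrix}0&1\\0&0\end{pmatrix}$ to $S$, which increases $m$ by two;
* replacing $M$ by $Mr_{e_{n+1}-e_1}$, which increases $n$ by one and, by (10), borders $X$ with entries from $R$.

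So we may assume $n-1=2m$.

**Step 2: construct a model with the same linking form.** Call a matrix $X'$ *good* if $g(F',X')\in E$ for every pair $(F',X')$ with $F'$ split. By (9) and (10), goodness is preserved by base change and by $X'\mapsto X'\oplus I$. We construct a good matrix with linking form $b_X$.

Let $F_1=[e_2-e_1|\cdots|e_{m+1}-e_1]$ and $G_1=F_1^*\Omega F_1$. Let $L$ be the upper unitriangular matrix with $L+\bar tL^*=G_1$. Then $(F_1,L)$ is a normal pair.

The skew matrix $L(1)-L(1)^T$ has all entries above the diagonal equal to $1$, so its determinant is $1$. Unimodular skew integer matrices of the same size are congruent. We may therefore assume $S-S^T=L(1)-L(1)^T$. Then
$$Z=A-L+\bar tL^*$$
satisfies $Z(1)=0$ and $Z+\bar tZ^*=0$.

Lemma 7(b) gives a pair $(F_2,I)$ such that $F_0=[F_1\,|\,F_2]$ is split and $F_1^*\Omega F_2=Z+\bar tI$. Put
$$Y=\begin{pmatrix}L+Z&Z\\I&I\end{pmatrix}.$$
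Then $\det Y=1$ and $(F_0,Y)$ is a pair. By (10),
$$g(F_1,L)\,g(F_0,Y)=g\left([F_1|F_1|F_2],\begin{pmatrix}L&G_1&Z+\bar tI\\0&L+Z&Z\\0&I&I\end{pmatrix}\right).$$
Change basis to the last $2m$ standard vectors followed by the vectors $(e_i,-e_i,0)$. The pair on the right becomes
$$\left([F_0\,|\,0],\begin{pmatrix}Y&-\bar tC^*\\C&A\end{pmatrix}\right),\qquad C=[\,\bar tL^*-Z\;|\;\bar tI\,].$$
The displayed block matrix has determinant $1$. The upper left block of its inverse is $X_0^{-1}$, where
$$X_0=Y+\bar t\,C^*A^{-1}C .$$
Thus $X_0^{-1}$ has entries in $R$ and determinant $\det A$. So $(F_0,X_0)$ is a regular pair, and
$$g(F_0,X_0)=g(F_1,L)\,g(F_0,Y).\tag{11}$$
Since $C$ is onto, the linking form of $X_0$ is $\bar tA^{-1}$ on $\operatorname{coker}A$, which is isometric to $b_X$.

The derivation of (11) uses only the Gram matrix $F_0^*\Omega F_0=X_0+\bar tX_0^*$. So (11) holds for any split matrix with this Gram matrix in place of $F_0$, with its first $m$ columns in place of $F_1$. By Proposition 9, $X_0$ is good.

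**Step 3: match the two matrices modulo $R$.** The columns of each of $F(1)$ and $F_0(1)$ are the edge vectors of a tree with $2m+1$ vertices. Make both pairs normal. Each tree then becomes a single star, so the two Gram matrices agree at $t=1$. Since $X(1)$ and $X_0(1)$ are upper unitriangular, $X(1)=X_0(1)$.

Identify the two linking forms with one form on a module $H$. Let $p,p_0:R^{2m}\to H$ be the quotient maps for $X$ and $X_0$. Because $sH=H$, both maps are onto even when restricted to $sR^{2m}$. Hence each step in
$$(p_0,0)\longrightarrow(p_0,p)\longrightarrow(p,p)\longrightarrow(p,0)$$
is achieved by composing with a block elementary matrix congruent to $I$ modulo $s$. We obtain $P\in GL_{4m}(R)$ with $P(1)=I$ and $(p_0,0)P=(p,0)$.

Put
$$\hat X=X\oplus I_{2m},\qquad X_1=P^*(X_0\oplus I_{2m})P .$$
The matrix $X_1$ is good. The matrices $\hat X$ and $X_1$ define the same $\mathbb Q(t)/R$-valued form on $R^{4m}$, and they agree at $t=1$. So $x=\hat X-X_1$ has entries in $sR$.

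**Step 4: exchange.** Stabilize $(F,X)$ to a normal pair $(\hat F,\hat X)$. By Lemma 7(b), choose a pair $(F',I)$ with $[\hat F\,|\,F']$ split and $\hat F^*\Omega F'=x+\bar tI$. The matrix
$$Y'=I-\hat X^{-1}x=\hat X^{-1}X_1$$
has entries in $R$, and so does its inverse $I+X_1^{-1}x$. Lemma 6, with $Y=y=I$, gives
$$g(\hat F,\hat X)\;g(F'-\hat F\hat X^{-*},\,Y')=g(F',I)\;g(\hat F-F'x^*,\,X_1).$$
The second and third factors lie in $E$ by Proposition 9. The fourth lies in $E$ because $X_1$ is good. Hence $g(\hat F,\hat X)\in E$, and so $M\in E$.

The converse implication was noted in the introduction. ∎

## 7. Proof of Theorem C

As in [V1], we produce unipotent elements and apply the following theorem. It is due to Bass–Milnor–Serre, Tits, Vaserstein, Raghunathan and Venkataramana; see [V2, §2].

> Let $\mathbf G$ be an absolutely almost simple group over a number field $K$, of $K$-rank at least two. Let $U^\pm$ be the unipotent radicals of two opposite proper parabolic $K$-subgroups. A subgroup of $\mathbf G(\mathcal O_K)$ that contains finite-index subgroups of both $U^\pm(\mathcal O_K)$ has finite index.

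Let $f\in R$ be the minimal polynomial of $\tau+\tau^{-1}$ evaluated at $t+\bar t$, with its sign chosen so that $f(1)>0$. Then $\mathcal A=R/(f)$ is an order in $\mathcal K=\mathcal A\otimes\mathbb Q$. The algebra $\mathcal K$ is $\mathbb Q(\tau)$ if $\tau\notin K$, and $K\times K$ otherwise.

Since $\tau$ is not a root of unity, the elements $s$, $1+t$ and $1+t+\dots+t^{n-1}$ are invertible in $\mathcal K$. So $h(u,v)=u^*\Omega v/(1+\bar t)$ is a nondegenerate Hermitian form on $V_n\otimes\mathcal K$. In both cases $\mathbf G_n=SU(h)$. Let $\Delta_n$ be the determinant-one part of the image of $B_n$. It preserves the lattice $V_n\otimes\mathcal A$.

**An isotropic vector.** Put $\epsilon=s\bar s$ and $\alpha_j=e_j-e_{j+1}$. By Lemma 4, there are $m$ and a unimodular $z\in V_m$ with $N(z)=f(2-\epsilon f)$. The image $w$ of $sz$ is isotropic. Two copies of $z$ on consecutive blocks of coordinates show that $\mathbf G_n$ has $K$-rank at least two for large $n$.

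Let $U$ be the unipotent radical of the stabilizer of $\mathcal Kw$. It is a Heisenberg group whose quotient by its centre is $w^\perp/\mathcal Kw$. An element of $U$ maps to the class of $y$ if it acts on $w^\perp$ by $u\mapsto u+h(y,u)w$.

**Roots spanning $w^\perp$.** For $u\in V_{m+1}$, choose an integer $c$ with $2c>N(u)(1)$. By Lemma 4, choose a balanced $z'$ supported beyond coordinate $m+3$ with $N(z')=2c-c^2\epsilon-N(u)$. Then
$$y_u=su+(1-c\epsilon)\alpha_{m+2}+sz'$$
is a root. It is congruent to $su$ modulo the span of the $\alpha_j$ with $j>m$.

The functional $z^*\Omega$ maps $V_{m+1}$ onto $R$ and vanishes on these $\alpha_j$. Fix a finite generating set of its kernel in $V_{m+1}$. Let $\mathcal Y_n$ consist of the roots $y_u$ for $u$ in this set, together with the $\alpha_j$ for $m<j<n$. All these roots are orthogonal to $z$, and for large $n$ they span $w^\perp$ over $\mathcal K$.

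**Unipotent elements.** For $y\in\mathcal Y_n$, put $y'=(1-\epsilon f)y+sz$. This is a root, since
$$N(y')=(1-\epsilon f)^2+\epsilon f(2-\epsilon f)=1 .$$
For all large $n$, both $r_y$ and $r_{y'}$ lie in $\rho(B_n)$ for every $y\in\mathcal Y_n$. Indeed, Proposition 3 handles $\alpha_{m+1}$ and the finitely many $y_u$. The remaining $\alpha_j$ are images of $\alpha_{m+1}$ under braids on strands $m+1,\dots,n$, and those braids fix $z$.

Modulo $f$ we have $y'=y+w$. Thus $r_y^{-1}r_{y'}$ acts on $w^\perp$ by $u\mapsto u-(y^*\Omega u)w$. It lies in $\Delta_n\cap U$ and maps to $-(1+t)y$. Conjugation by $r_y$ multiplies this class by $-\bar t$.

The image of $\Delta_n\cap U$ therefore contains $(1+t)\mathcal Ay$ for every $y\in\mathcal Y_n$. So it is a full lattice in $w^\perp/\mathcal Kw$. Commutators give a full lattice in the centre of $U$. Hence $\Delta_n$ contains a finite-index subgroup of $U(\mathcal O_K)$.

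**The opposite radical.** Choose $u\in V_{m+1}$ with $z^*\Omega u=1$, and put $r=r_{y_u}$. This reflection lies in $\rho(B_n)$ for large $n$. The element
$$h(w,rw)=-h(w,y_u)\,(y_u^*\Omega w)$$
is invertible in $\mathcal K$. So $rUr^{-1}$ is the unipotent radical of an opposite parabolic subgroup. Since $r$ normalizes $\Delta_n$, the quoted theorem applies. ∎

## References

[BHS] H. Bass, A. Heller and R. G. Swan, *The Whitehead group of a polynomial extension*, Publ. Math. IHÉS 22 (1964).

[BBB] V. Bharathram, J. S. Birman and T. E. Brendle, *The Burau representation of the braid group is faithful for n = 4*, arXiv:2607.05283.

[Bg] S. Bigelow, *The Burau representation is not faithful for n = 5*, Geom. Topol. 3 (1999).

[Bi] J. S. Birman, *Braids, Links, and Mapping Class Groups*, Ann. of Math. Studies 82, 1974.

[CI] M. Calvez and T. Ito, *Garside-theoretic analysis of Burau representations*, arXiv:1401.2677.

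[Cl] F. J.-B. J. Clauwens, *The adjoint group of an Alexander quandle*, arXiv:1011.1587.

[FV] M. Fried and H. Völklein, *The inverse Galois problem and rational points on moduli spaces*, Math. Ann. 290 (1991).

[L1] D. Lee, *Salter's question on the image of the Burau representation of $B_3$*, arXiv:2405.16607.

[L2] D. Lee, *Salter's question on the image of the Burau representation of $B_4$*, arXiv:2412.11853.

[Ra] A. Ranicki, *Blanchfield and Seifert algebra in high dimensional knot theory*, Mosc. Math. J. 3 (2003); arXiv:math/0212187.

[Sa] N. Salter, *Linear-central filtrations and the image of the Burau representation*, Geom. Dedicata 211 (2021); arXiv:1903.11209.

[Sq] C. Squier, *The Burau representation is unitary*, Proc. Amer. Math. Soc. 90 (1984).

[V1] T. N. Venkataramana, *Image of the Burau representation at d-th roots of unity*, Ann. of Math. 179 (2014); arXiv:1205.6543.

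[V2] T. N. Venkataramana, *Monodromy of cyclic coverings of the projective line*, Invent. Math. 197 (2014); arXiv:1204.4778.

[W] G. E. Wall, *The structure of a unitary factor group*, Publ. Math. IHÉS 1 (1959).
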